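\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{TT}{Theorem}[section]
\newtheorem{LL}[TT]{Lemma}
\newtheorem{CC}[TT]{Corollary}
\newtheorem{PP}[TT]{Proposition}
\theoremstyle{definition}
\newtheorem{DD}[TT]{Definition}
\newtheorem{RR}[TT]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ph}{\mathrm{ph}}

\title{On the smooth type of symplectically homeomorphic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Eliashberg--Gromov theorem raises the question of whether a symplectic manifold is determined by its underlying topological symplectic structure. We show that not even its diffeomorphism type is. In every even dimension at least $40$ we construct two closed symplectic manifolds, one of them flat K\"ahler, which are symplectically homeomorphic but not diffeomorphic. We obtain the same result for contact manifolds in every odd dimension at least $41$.

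The manifolds are told apart by a product formula. It resembles the one used by Courte and Porcelli \cite{CP} for Whitehead torsion, with a framed bordism class in place of the Euler characteristic.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $X$ and $X'$ be symplectic manifolds. A homeomorphism $h:X\to X'$ is \emph{symplectic} if every point has a neighbourhood on which $h$ is a uniform limit of smooth symplectic embeddings, and the same holds for $h^{-1}$. By the theorem of Eliashberg and Gromov \cite{El,Gr}, a diffeomorphism with this property preserves the symplectic form. An atlas whose transition maps are symplectic homeomorphisms defines a \emph{topological symplectic manifold}, and every symplectic manifold has an underlying one.

This paper is about the \emph{uniqueness of smoothings}: must two closed symplectic manifolds which are symplectically homeomorphic be symplectomorphic, or at least diffeomorphic? For surfaces the answer is yes, by Moser's theorem. We know of no earlier answer in any higher dimension.

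Symplectic homeomorphisms are known to be rigid in some respects and flexible in others. Humili\`ere, Leclercq and Seyfaddini \cite{HLS} showed that a smooth image of a coisotropic submanifold is coisotropic. Buhovsky and Opshtein \cite{BO} showed that the area of a symplectic disc of high codimension can change, and Buhovsky, Humili\`ere and Seyfaddini \cite{BHS} showed that the Arnold conjecture fails for Hamiltonian homeomorphisms. These flexible examples are self-maps of a single smooth symplectic manifold.

The closest result to our question is that of Cristofaro-Gardiner and Zhang \cite{CGZ}, who associate a Lipschitz structure to every topological symplectic manifold. Thus a topological symplectic structure does remember something beyond the topology. We show that it does not remember the smooth structure.

\begin{RR}
The definition of a symplectic homeomorphism has to be local if it is to be used for atlases. If one asks for $h$ to be a limit of globally defined symplectomorphisms, the question above is empty.
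\end{RR}

\begin{TT}\label{thm:main}
For every $n\geq 20$ there are closed symplectic manifolds $X_0$ and $X_1$ of dimension $2n$ and a symplectic homeomorphism $h:X_1\to X_0$, such that $X_0$ and $X_1$ are not diffeomorphic.

Moreover $X_0$ is a flat K\"ahler manifold, $h$ is bi-Lipschitz, and $h$ is a smooth symplectomorphism outside a closed submanifold of codimension $25$.
\end{TT}

\begin{CC}
In every even dimension at least $40$:
\begin{enumerate}
\item some closed topological symplectic manifold underlies two non-diffeomorphic smooth symplectic manifolds;
\item some symplectic homeomorphism between closed manifolds is not a uniform limit of diffeomorphisms.
\end{enumerate}
\end{CC}
\begin{proof}
The map $h$ identifies the topological symplectic manifolds underlying $X_1$ and $X_0$, and there is no diffeomorphism $X_1\to X_0$.
\end{proof}

Our method has a parallel in the work of Courte and Porcelli on nearby Lagrangians \cite[Theorems 1.2 and 1.5]{CP}. They encounter a family of $h$-cobordisms spread over a closed manifold $M$, reduce it to its fibre over one point of $M$, and show that the total is this fibre multiplied by $\chi(M)$. For them this is a source of vanishing theorems.

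We use a similar reduction to prove a non-vanishing theorem, although none of their statements is needed as an input. In place of Whitehead torsion we consider the \emph{smoothing class} $s$ of a family of diffeomorphisms (Section~\ref{sec:families}). For a family $\psi$ supported near a sphere, and an embedding $j$ of a neighbourhood of the sphere into Euclidean space, Theorem~\ref{thm:product} gives
\[
s(j_*\psi)=s(\psi)\pm[\text{the sphere, framed by }j]\cdot(\text{the class of $\psi$ over one point of the sphere}).
\]
The multiplier is now an element of a stable homotopy group of spheres. For $S^{11}$ it can be non-zero, although $\chi(S^{11})=0$, and the $h$-principle for Lagrangian immersions allows us to realise it with $j$ symplectic. Taking for $\psi$ a cut-off cotangent lift, we obtain a family of symplectomorphisms of a ball with non-zero smoothing class. The manifold $X_1$ is obtained by regluing $X_0$ using this family, and $h$ is a form of the Alexander trick.

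\begin{RR}[Sources of the other ingredients]
The product formula is a version of the pairings of Milnor--Munkres--Novikov and Bredon \cite{Br,Lev}. The class over a point comes from Milnor's example of a topologically trivial vector bundle \cite{Mi}. Propagating exotic spheres through Morlet's equivalence by composition is a technique of Burghelea--Lashof \cite{BL} and Crowley--Schick \cite{CS}. Cotangent lifts of exotic diffeomorphisms were used by Seidel \cite{Se} and Dimitroglou Rizell--Evans \cite{DRE}. The plan of building exotic symplectic manifolds from mapping tori is due to Hajduk--Tralle \cite{HT}. Casals, Keating and Smith \cite{CKS} found smoothly exotic symplectomorphisms of a ball for a non-standard symplectic form. The Alexander trick requires the standard one.
\end{RR}

\subsection{Applications to contact homeomorphisms}

Contact homeomorphisms are defined in the same way, using contact embeddings. The contact version of the Eliashberg--Gromov theorem is proved in \cite{MS}. The homeomorphism in Theorem~\ref{thm:main} is given by an explicit formula which lifts to $1$-jet bundles, and this yields the following.

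\begin{TT}\label{thm:contact}
For every $n\geq 20$ there are closed contact manifolds $Y_0$ and $Y_1$ of dimension $2n+1$ and a bi-Lipschitz contact homeomorphism $Y_1\to Y_0$, such that $Y_0$ and $Y_1$ are not diffeomorphic.
\end{TT}

\begin{RR}[What is not covered]
All our examples are aspherical, and this is used to prove that they are not diffeomorphic. We do not settle the question for simply connected manifolds or in low dimensions. Nor do we construct a topological symplectic manifold with no smoothing.
\end{RR}

\section{Families of diffeomorphisms}\label{sec:families}

In this section we recall the smoothing theory we need, following \cite{KS}, and construct a family of diffeomorphisms of $\R^{12}$.

We write $N^+$ for the one-point compactification of $N$, and $P^k=S^{k-1}\cup_7e^k$ for the mod $7$ Moore space. The space $\Top/O$ is an infinite loop space under Whitney sum, and $\Top/O\to BO$ is an infinite loop map \cite{BV}. We write $E^0(K)=[K,\Top/O]$, and
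\[
\delta:E^0(K)\to KO^0(K)
\]
for the induced map. Both theories are reduced, and stable maps act on them compatibly with $\delta$. The members of a compact family of compactly supported maps are always supported in a common compact set.

\subsection{Smoothings}

Let $N$ be a smooth manifold of dimension at least $5$ which is closed, or is the interior of a compact manifold.

\begin{DD}
A \emph{smoothing} of $N$ is a homeomorphism $g:N'\to N$ from a smooth manifold, which is a diffeomorphism outside a compact set. Two smoothings are \emph{concordant} if they are the ends of a smoothing of $N\times[0,1]$.
\end{DD}

The bundles $TN$ and $(g^{-1})^*TN'$ are two vector bundle structures on the tangent microbundle of $N$, and they agree near infinity. Their stable difference is a class $s(g)\in E^0(N^+)$.

\begin{PP}[{\cite[Essay IV]{KS}}]\label{prop:KS}
The class $s(g)$ has the following properties.
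\begin{enumerate}
\item It depends only on the concordance class of $g$, and vanishes if $g$ is a diffeomorphism.
\item If $g$ is extended by the identity along an open embedding $N\subset N_1$, its class is pulled back along the collapse map $N_1^+\to N^+$.
\item The class $\delta s(g)$ is the difference $(g^{-1})^*TN'-TN$.
\item If $N$ and $N'$ map smoothly to a manifold $W$, compatibly with $g$, and $B\to W$ is a smooth fibre bundle with closed fibres, then the class of $N'\times_WB\to N\times_WB$ is the pullback of $s(g)$.
\end{enumerate}
\end{PP}

\subsection{The parameter space}\label{sec:S}

Let $\zeta$ be a primitive $7$th root of unity, and identify $\Z[\zeta]\subset\Z[\zeta]\otimes\R$ with $\Z^6\subset\R^6$. Let $S_0$ be the mapping torus of multiplication by $\zeta$ on $\R^6/\Z^6$. It is a closed orientable flat $7$-manifold. For the rest of the paper we fix $n\geq 20$ and set
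\[
S=S_0\times T^{n-20},\qquad W=S\times\R/\Z .
\]
Thus $\dim W=n-12$. We write points of $W$ as $w=(\theta,t)$.

\begin{LL}\label{lem:moore}
There are a map $\kappa:S\to P^6$ and a stable map $\sigma:P^6\to S_+$ such that $\kappa\circ\sigma$ is a stable equivalence.
\end{LL}
\begin{proof}
It is enough to treat $S_0$. We have
\[
H^6(S_0)\cong H_1(S_0)\cong\Z\oplus\Z[\zeta]/(\zeta-1)\cong\Z\oplus\Z/7,
\]
so the torsion subgroup of $H_5(S_0)$ is a direct summand $\Z/7$. Choose a class in $H^5(S_0;\Z/7)$ which is non-zero on it. The homotopy groups of $P^6$ are $7$-groups and vanish in degrees $6$ and $7$, so this class lifts along $P^6\to K(\Z/7,5)$ to a map $\kappa$.

The stable stems $\pi_k^s$ have no $7$-torsion for $k<11$. Hence $\pi_5^s(S_0)\to H_5(S_0)$ is an isomorphism after localising at $7$. A generator of the summand $\Z/7$ is therefore represented by a stable class of order $7$, which extends to a stable map $\sigma$ from $P^6$. The composite $\kappa\circ\sigma$ is an isomorphism on homology.
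\end{proof}

Smashing $\sigma$ with a stable section of $(\R/\Z)_+\to S^1$ gives a stable map $\bar\sigma:P^7\to W_+$.

\subsection{The smoothing class of a family}

Let $U\subseteq\R^{24}$ be open and diffeomorphic to the interior of a compact manifold. Let $\psi=\{\psi_\theta\}_{\theta\in S}$ be a smooth family in $\Diff_c(U)$. Its mapping torus is the smooth manifold
\[
T_\psi=U\times S\times[0,1]\big/\,(z,\theta,1)\sim(\psi_\theta(z),\theta,0).
\]

\begin{DD}
A \emph{topological trivialisation} of $\psi$ is a continuous family $\Theta_{\theta,t}\in\Homeo_c(U)$, $t\in[0,1]$, with $\Theta_{\theta,0}=\Id$ and $\Theta_{\theta,1}=\psi_\theta$. It defines a smoothing
\[
g_\Theta:T_\psi\to U\times W,\qquad (z,\theta,t)\mapsto(\Theta_{\theta,t}(z),\theta,t).
\]
The \emph{smoothing class} of $(\psi,\Theta)$ is
\[
s(\psi,\Theta)=\bar\sigma^*s(g_\Theta)\in E^0(U^+\wedge P^7).
\]
\end{DD}

The derivative $D\psi:U\times S\to\GL_{24}(\R)$ has compact support, so it defines a class $[D\psi]\in KO^{-1}(U^+\wedge S_+)$.

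\begin{LL}\label{lem:derivative}
We have $\delta s(\psi,\Theta)=\pm\sigma^*[D\psi]$ in $KO^0(U^+\wedge P^7)=KO^{-1}(U^+\wedge P^6)$.
\end{LL}
\begin{proof}
The tangent bundle of $T_\psi$ is the sum of $TW$ and the vertical tangent bundle. Transported to $U\times W$, the latter is obtained from the trivial bundle by clutching along $t=0$ with $D\psi_\theta\circ\psi_\theta^{-1}$. This function is homotopic to $D\psi_\theta$ through the compactly supported functions $D\psi_\theta\circ\Theta_{\theta,t}^{-1}$. Now apply Proposition~\ref{prop:KS}(3).
\end{proof}

For a compactly supported homeomorphism $f$ of Euclidean space and $\rho\in[0,1]$, we write
\begin{equation}\label{eq:alex}
f^\rho(z)=\rho f(z/\rho)\quad(\rho>0),\qquad f^0=\Id .
\end{equation}
This is the Alexander trick. It is continuous in $(f,\rho)$, so it contracts $\Homeo_c(\R^m)$.

\begin{LL}\label{lem:euclid}
If $U=\R^{24}$, then topological trivialisations exist, and
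\[
s(\psi):=s(\psi,\Theta)\in E^0(P^{31})
\]
does not depend on $\Theta$. If $\psi$ is null-homotopic in $\Diff_c(\R^{24})$, then $s(\psi)=0$.
\end{LL}
\begin{proof}
By \eqref{eq:alex}, trivialisations exist and any two are homotopic relative to $t=0,1$. They therefore give concordant smoothings. A smooth null-homotopy which is stationary near its ends gives a $g_\Theta$ which is a diffeomorphism.
\end{proof}

\subsection{A family on a disc}

Write $\Top(m)=\Homeo(\R^m)$. We use three classical results.

\begin{TT}[Milnor {\cite[Lemma 9.1]{Mi}}]\label{thm:milnor}
There is a map $P^8\to\Top/O$ whose image in $KO^0(P^8)\cong\Z/7$ is non-zero.
\end{TT}

Indeed, after localising at $7$ both $\pi_8BO$ and $\pi_8B\Top\cong\pi_8(G/\Top)$ are free of rank one. The map between them has cokernel $\Z/7$, since $\pi_7(\Top/O)\cong\Z/28$. So the generator of $\pi_8BO$, pulled back to $P^8$, is topologically trivial.

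\begin{TT}[Adams \cite{Ad}, Cohen--Neisendorfer \cite{CN}]\label{thm:adams}
There is a map $P^{20}\to P^8$ which induces an isomorphism on complex $K$-theory, and hence on $KO^0$.
\end{TT}

\begin{TT}[{Morlet; see \cite{BL}, \cite[Essay V]{KS}, \cite{CSS}}]\label{thm:morlet}
Let $m\geq 5$. The map $\Top(m)/O(m)\to\Top/O$ is $(m+1)$-connected. There is a weak equivalence $\Diff_c(\R^m)\simeq\Omega^{m+1}(\Top(m)/O(m))$, under which the derivative $\Diff_c(\R^m)\to\Omega^m\GL_m(\R)$ corresponds, up to sign, to the $(m+1)$-fold looping of $\Top(m)/O(m)\to BO(m)$.
\end{TT}

\begin{PP}\label{prop:f}
There is a smooth family $f_{\theta,t}\in\Diff_c(\R^{12})$, $(\theta,t)\in S\times[0,1]$, equal to the identity for $t$ near $0$ and $1$, whose derivative
\[
df:(\R^{12}\times(0,1))^+\wedge S_+=S^{13}\wedge S_+\to\GL_{12}(\R)
\]
has the following properties.
\begin{enumerate}
\item It is null-homotopic as a pointed map to $\Top(12)$.
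\item The class $\sigma^*[df]\in KO^{-1}(S^{13}\wedge P^6)=KO^0(P^{20})\cong\Z/7$ is non-zero.
\end{enumerate}
\end{PP}
\begin{proof}
Lift the map of Theorem~\ref{thm:milnor} to $\Top(12)/O(12)$, and precompose with the map of Theorem~\ref{thm:adams}. Since $P^{20}=S^{13}\wedge P^7$, Theorem~\ref{thm:morlet} turns the result into a pointed map $P^7\to\Diff_c(\R^{12})$. Its derivative is adjoint to a map $P^{20}\to BO(12)$ which is stably non-trivial and is null-homotopic in $B\Top(12)$. Pull this family back along
\[
S\times[0,1]\xrightarrow{\kappa\times\Id}P^6\times[0,1]\to P^7
\]
and approximate it by a smooth one. Property (2) follows from Lemma~\ref{lem:moore}.
\end{proof}

\section{Products with a framed sphere}\label{sec:product}

In this section we compute how the smoothing class of a family supported near a sphere depends on the embedding of the sphere. Write $z=(x,y)\in\R^{12}\times\R^{12}$, and let
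\begin{equation}\label{eq:U}
U=\{|x|<R,\ r_1<|y|<r_2\}\cong S^{11}\times\R^{13},
\end{equation}
where $R>0$ and $0<r_1<r_2$. Fix a unit vector $y_0$, and let $\ell\cong\R^{13}$ be the part of $U$ where $y/|y|=y_0$. Write $\iota:S^{13}=\ell^+\to U^+$ and $i:U\to\R^{24}$ for the inclusions.

For an embedding $j:U\to\R^{24}$, let $j_*\psi$ be the family $j\psi_\theta j^{-1}$, extended by the identity. For $\gamma\in\pi_{11}^s$ and $c\in E^0(P^{20})$, let $\gamma\cdot c\in E^0(P^{31})$ be the pullback of $c$ along $\gamma\wedge\Id$.

\begin{TT}\label{thm:product}
Let $j:U\to\R^{24}$ be an orientation-preserving embedding, and let $u\in\pi_{11}\GL^+_{24}(\R)=\pi_{11}O$ be the class of $Dj$. Let $\psi$ be a smooth family in $\Diff_c(U)$ with a topological trivialisation $\Theta$. Then
\[
s(j_*\psi)=s(i_*\psi)\pm J(u)\cdot\iota^*s(\psi,\Theta),
\]
where $J:\pi_{11}O\to\pi_{11}^s$ is the $J$-homomorphism.
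\end{TT}
\begin{proof}
Let $\pi_i,\pi_j:S^{24}\to U^+$ be the two collapse maps. By Proposition~\ref{prop:KS}(2) and Lemma~\ref{lem:euclid},
\[
s(j_*\psi)-s(i_*\psi)=(\pi_j-\pi_i)^*s(\psi,\Theta).
\]
We have $U^+=S^{11}_+\wedge S^{13}$. The cofibre of $\iota$ is $S^{24}$, and the projection $r:U^+\to S^{13}$ satisfies $r\iota=\Id$. Since $i$ and $j$ both preserve orientation, $\pi_i$ and $\pi_j$ have the same degree on the cofibre. Hence, stably,
\[
\pi_j-\pi_i=\iota\circ\gamma,\qquad\gamma=r\pi_j-r\pi_i\in\pi_{11}^s .
\]
By the Pontryagin--Thom construction, $r\pi_j$ is the bordism class of $S^{11}$ with the stable framing
\[
TS^{11}\oplus\R^{13}=TU|_{S^{11}}\xrightarrow{Dj}\R^{24},
\]
and likewise for $r\pi_i$. The framing given by $i$ extends over the disc, and the framing given by $j$ differs from it by $u$. So $\gamma=\pm J(u)$.
\end{proof}

The next statement shows that the correction term can be non-zero. It is a computation with Bernoulli numbers, which we carry out in Appendix~\ref{sec:app}.

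\begin{PP}\label{prop:alpha}
Let $\gamma\in\pi_{11}^s\cong\Z/504$ have order divisible by $7$, and let $c\in E^0(P^{20})$ satisfy $\delta c\neq0$. Then $\gamma\cdot c\neq0$.
\end{PP}

\section{Symplectic homeomorphisms and smoothing classes}\label{sec:homeo}

\subsection{Rephrasing Theorem~\ref{thm:main}}

In Section~\ref{sec:lifts} we will prove:

\begin{TT}\label{thm:family}
There is a smooth family $\varphi=\{\varphi_\theta\}_{\theta\in S}$ in $\Symp_c(\R^{24})$ with $s(\varphi)\neq0$.
\end{TT}

Here $\R^{24}$ carries the standard form $d\lambda$, where $\lambda=\frac12(y\cdot dx-x\cdot dy)$. In this section we fix such a family and deduce Theorems~\ref{thm:main} and~\ref{thm:contact}. Let $D\subset\R^{24}$ be a closed ball centred at $0$ whose interior contains the supports of all the $\varphi_\theta$. We regard $D$ as a subset of a large square torus $T^{24}$.

\subsection{The manifolds $X_0$ and $Y_0$}

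By construction $W=\R^{n-12}/\Gamma$, where $\Gamma$ is a group of affine maps with integer coefficients and with linear parts in $\Z/7$. Let $\mathcal A$ be the sheaf of functions on $W$ which, in these coordinates, are affine with integer coefficients. Set
\[
B=T^*W/d\mathcal A,\qquad\widehat B=J^1W/j^1\mathcal A,
\]
where $\mathcal A$ acts by fibrewise translations. Both are torus bundles over $W$, and both have a zero section.

We write $(\tau,\tau_0)\in T^*_\theta S\times\R$ for a covector at $(\theta,t)$, and $v$ for the remaining coordinate on $J^1W$. The contact form $dv-\tau\,d\theta-\tau_0\,dt$ descends to $\widehat B$, and the canonical symplectic form descends to $B$.

A $\Gamma$-invariant Euclidean metric makes $B$ a flat K\"ahler manifold. The translations of $\R^{n-12}$ and the additions of affine functions generate a Heisenberg group $\mathbb H$, which acts simply transitively on $J^1\R^{n-12}$. The manifold $\widehat B$ is the quotient by a discrete subgroup of $\mathbb H\rtimes\Z/7$, so it is an infranilmanifold.

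We define
\[
X_0=T^{24}\times B,\qquad Y_0=T^{24}\times\widehat B .
\]
These are infranilmanifolds of dimensions $2n$ and $2n+1$, and $X_0$ is flat K\"ahler. Near $D\times\widehat B$ we have the contact form
\[
\alpha=dv-\tau\,d\theta-\tau_0\,dt-\lambda .
\]
Its almost contact structure is homotopic to the product one, so it extends over $Y_0$. An almost contact structure which is contact near a closed set is homotopic, relative to that set, to a contact structure \cite[Theorem 1.1]{BEM}. We may therefore fix a contact structure on $Y_0$ which equals $\ker\alpha$ near $D\times\widehat B$.

\subsection{The Alexander trick}

Since $H^1_c(\R^{24})=0$, there is a unique compactly supported function $a_\theta$ with $\varphi_\theta^*\lambda=\lambda+da_\theta$. Regard $\varphi$ as a map $\R^{24}\times S\to\R^{24}$ and $a$ as a function on $\R^{24}\times S$. Then
\begin{equation}\label{eq:eta}
\varphi^*\lambda=\lambda+da-\eta,
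\end{equation}
where the $1$-form $\eta$ has only $d\theta$-components. We write its value as $\eta_\theta(z)\in T^*_\theta S$. Both $a$ and $\eta$ vanish for $z\notin D$.

Let $\rho:[0,1]\to[0,1]$ be smooth. We define a self-map $H_\rho$ of $\R^{24}\times J^1(S\times[0,1])$. It fixes $\theta$ and $t$, it is the identity where $\rho(t)=0$, and elsewhere it is given by
\begin{equation}\label{eq:H}
\begin{aligned}
z&\mapsto\rho\,\varphi_\theta(z/\rho), &\qquad \tau&\mapsto\tau+\rho^2\eta_\theta(z/\rho),\\
v&\mapsto v+\rho^2a_\theta(z/\rho), & \tau_0&\mapsto\tau_0+2\rho\rho'\,a_\theta(z/\rho),
\end{aligned}
\end{equation}
with $\rho$ and $\rho'$ evaluated at $t$.

\begin{LL}\label{lem:H}
\begin{enumerate}
\item Over $\{\rho>0\}$, the map $H_\rho$ is a diffeomorphism preserving $\alpha$.
\item The map $H_\rho$ is a bi-Lipschitz homeomorphism.
\item If $\rho_\varepsilon\to\rho$ in $C^1$, then $H_{\rho_\varepsilon}\to H_\rho$ and $H_{\rho_\varepsilon}^{-1}\to H_\rho^{-1}$ uniformly.
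\end{enumerate}
\end{LL}
\begin{proof}
Put $F(z,\theta,t)=\rho\,\varphi_\theta(z/\rho)$. The form $\lambda$ is homogeneous of degree two and vanishes on the radial vector field. Hence, for any map $G$ to $\R^{24}$, we have $(\rho G)^*\lambda=\rho^2G^*\lambda$. Apply this to $G=\varphi_\theta(z/\rho)$ and to $G=z/\rho$, and use \eqref{eq:eta}. With $a$ and $\eta$ pulled back along $(z,\theta,t)\mapsto(z/\rho,\theta)$, we find
\[
F^*\lambda-\lambda=\rho^2(da-\eta)=d(\rho^2a)-2\rho\rho'a\,dt-\rho^2\eta .
\]
By \eqref{eq:H}, the right-hand side is also the change in $dv-\tau\,d\theta-\tau_0\,dt$ under $H_\rho$. So $H_\rho^*\alpha=\alpha$. The data $(a,\eta)$ of the family $\varphi^{-1}$ are $(-a\circ\varphi^{-1},-\eta\circ\varphi^{-1})$, so the same formula applied to $\varphi^{-1}$ gives an inverse of $H_\rho$. This proves (1).

Each component of $H_\rho-\Id$ is the product of $\rho$, $\rho^2$ or $\rho\rho'$ with a smooth compactly supported function of $(z/\rho,\theta)$. Such a product extends continuously by zero to $\rho=0$, as a function of $(z,\theta,\rho,\rho')$. This gives (3) and the continuity of $H_\rho^{\pm1}$. Differentiating once loses at most one power of $\rho$, so the first derivatives are bounded on $\{\rho>0\}$. This gives (2).
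\end{proof}

The map $H_\rho$ is the identity for $z\notin D$, and it commutes with the translations by $j^1\mathcal A$. It therefore acts on the part $\{0<t<1\}$ of $Y_0$ and, forgetting $v$, on the same part of $X_0$. Where $\rho>0$ it preserves the contact structure and the symplectic form respectively. For $\rho\equiv1$ the formula does not involve $t$, and defines an automorphism $\Phi$ of the whole of $Y_0$ or $X_0$.

From now on, we fix $\rho$ with $\rho^{-1}(0)=[0,\frac13]$ and $\rho=1$ on $[\frac23,1]$.

\begin{DD}
The manifold $X_1$ is obtained by gluing the two open subsets $\{0<t<1\}$ and $\{|t|<\frac14\}$ of $X_0$. A point $p$ of the first is identified with the point $p$ of the second if $0<t<\frac14$, and with the point $\Phi(p)$ if $\frac34<t<1$. The map
\[
h:X_1\to X_0
\]
is $H_\rho$ on the first subset and the inclusion on the second. We define $Y_1$ and $\hat h:Y_1\to Y_0$ in the same way.
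\end{DD}

Thus $X_1$ is the closed symplectic manifold obtained by cutting $X_0$ along $\{t=0\}$ and regluing by $\Phi$. Similarly $Y_1$ is a closed contact manifold. The maps $h$ and $\hat h$ are well defined because $H_\rho=\Id$ for $t\leq\frac13$ and $H_\rho=\Phi$ for $t\geq\frac23$.

\begin{PP}\label{prop:homeo}
The map $h$ is a bi-Lipschitz symplectic homeomorphism, and is a smooth symplectomorphism outside $\{z=0,\ t=\frac13\}$. The map $\hat h$ is a bi-Lipschitz contact homeomorphism.
\end{PP}
\begin{proof}
Both are bi-Lipschitz homeomorphisms by Lemma~\ref{lem:H}(2). On $\{|t|<\frac14\}$ there is nothing more to check. On $\{0<t<1\}$, put $\rho_\varepsilon=\varepsilon+(1-\varepsilon)\rho$. This function is positive, so $H_{\rho_\varepsilon}$ is a smooth symplectomorphism, respectively contactomorphism, of $\{0<t<1\}$. As $\varepsilon\to0$, these maps and their inverses converge uniformly to $H_\rho$ and its inverse.

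Finally, $H_\rho$ is smooth where $t\neq\frac13$, and it is the identity near any point with $t=\frac13$ and $z\neq0$.
\end{proof}

\begin{PP}\label{prop:nonzero}
The classes $s(h)\in[X_0,\Top/O]$ and $s(\hat h)\in[Y_0,\Top/O]$ are non-zero.
\end{PP}
\begin{proof}
Multiply $a$ and $\eta$ by a parameter $\mu\in[0,1]$ in \eqref{eq:H}, both in the gluing map $\Phi$ and in $H_\rho$. The gluing maps form a smooth isotopy, and the maps $H_\rho$ form an isotopy of homeomorphisms. So we obtain a concordance between $h$ and the smoothing $h_0$ corresponding to $\mu=0$.

Let $\Theta_{\theta,t}=\varphi_\theta^{\rho(t)}$, and let $g$ be the smoothing of $T^{24}\times W$ obtained from $g_\Theta$ by extending by the identity outside $D\times W$. Then $h_0$ is the fibre product of $g$ with $B\to W$. By Proposition~\ref{prop:KS}(2) and (4), $s(h)$ is the pullback of $s(g_\Theta)$ along
\[
(X_0)_+\to T^{24}_+\wedge W_+\to S^{24}\wedge W_+ .
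\]
The first map has a section. The second has a stable section, since the top cell of a torus splits off stably. Moreover $s(g_\Theta)\neq0$, because $\bar\sigma^*s(g_\Theta)=s(\varphi)\neq0$. Hence $s(h)\neq0$. The argument for $\hat h$ is the same, with $\widehat B$ in place of $B$.
\end{proof}

\subsection{From concordance to diffeomorphism}

\begin{TT}\label{thm:rigid}
Let $N$ be a closed infranilmanifold of dimension at least $5$.
\begin{enumerate}
\item \emph{(\cite{Au,LR})} Every homotopy equivalence $N\to N$ is homotopic to a diffeomorphism.
\item \emph{(\cite{FH})} Every homotopy equivalence $N\times[0,1]\to N\times[0,1]$ which restricts to a homeomorphism of the boundary is homotopic, relative to the boundary, to a homeomorphism.
\end{enumerate}
\end{TT}

\begin{CC}\label{cor:rigid}
Let $N$ be as above and let $g:N'\to N$ be a smoothing. If $N'$ is diffeomorphic to $N$, then $s(g)=0$.
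\end{CC}
\begin{proof}
Let $k:N\to N'$ be a diffeomorphism. By (1), after precomposing $k$ with a diffeomorphism of $N$, we may assume that $gk$ is homotopic to the identity. By (2) there is then a self-homeomorphism of $N\times[0,1]$ which is $gk$ at one end and the identity at the other. This is a concordance, so $s(g)=s(gk)=0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:contact} from Theorem~\ref{thm:family}]
Proposition~\ref{prop:homeo} provides the homeomorphisms, with the stated regularity. By Proposition~\ref{prop:nonzero} and Corollary~\ref{cor:rigid}, $X_1$ is not diffeomorphic to $X_0$, and $Y_1$ is not diffeomorphic to $Y_0$.
\end{proof}

\section{Cotangent lifts and the construction of $\varphi$}\label{sec:lifts}

In this section we prove Theorem~\ref{thm:family}. We first spread the family $f$ of Proposition~\ref{prop:f} over a sphere of covectors. We then compute its class over one point of the sphere, and finally change the framing of the sphere.

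\subsection{Spreading over a sphere}

The cotangent lift of $f_{\theta,t}$ is the symplectomorphism
\[
F_{\theta,t}(x,y)=\big(f_{\theta,t}(x),\ df_{\theta,t}(x)^{-T}y\big)
\]
of $\R^{24}$. For each $\theta$ this is a Hamiltonian loop in $t$. Its Hamiltonian is linear in $y$ and vanishes for large $|x|$.

Let $\chi:\R^{12}\to[0,1]$ be smooth, compactly supported and equal to $1$ near $0$. Multiply the Hamiltonian by $\chi(y)$, and let $\Psi_{\theta,t}\in\Symp_c(\R^{24})$ be the resulting flow. Since $df^{-T}$ is bounded, there is $\epsilon>0$ such that $\Psi_{\theta,t}=F_{\theta,t}$ on $\{|y|\leq\epsilon\}$ for all $(\theta,t)$. We set
\[
\psi_\theta=\Psi_{\theta,1}.
\]
As $f_{\theta,1}=\Id$, the family $\psi$ is supported in a compact subset of $\{y\neq0\}$. The null-homotopy $\Psi$ is not supported there, but we can find a topological one which is.

\begin{LL}\label{lem:EK}
Let $(K,K_0)$ be a compact pair and let $\beta:(K,K_0)\to(\Top(m),\Id)$ be null-homotopic relative to $K_0$. Then there is a map $\beta':(K,K_0)\to(\Homeo_c(\R^m),\Id)$ which agrees with $\beta$ on the unit disc.
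\end{LL}
\begin{proof}
Let $C\subset\R^m$ be compact. By Edwards--Kirby \cite[Theorem 5.1]{EK}, to every homeomorphism close enough to the identity in $\Top(m)$ one can assign a homeomorphism which agrees with it on $C$ and is supported in a fixed compact neighbourhood of $C$. The assignment is continuous and preserves the identity.

Choose $C$ to contain the images of the unit disc throughout the null-homotopy. Subdividing the null-homotopy gives maps $\Id=\beta_0,\beta_1,\dots,\beta_N=\beta$ such that each $\beta_k\beta_{k-1}^{-1}$ is close to the identity. Apply the assignment to these and compose the results.
\end{proof}

\begin{LL}\label{lem:toptriv}
The family $\psi$ has a topological trivialisation $\Theta$ supported in a compact subset of $\{y\neq0\}$.
\end{LL}
\begin{proof}
By polar decomposition, $df^{-T}$ is homotopic to $df$. So it is null-homotopic in $\Top(12)$, by Proposition~\ref{prop:f}(1). Lemma~\ref{lem:EK} gives a continuous family $\beta'_{x,\theta,t}\in\Homeo_c(\R^{12})$ which agrees with $df_{\theta,t}(x)^{-T}$ on the unit disc, and which is the identity if $|x|$ is large or $t\in\{0,1\}$. With the notation \eqref{eq:alex}, put
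\[
G'_{\theta,t}(x,y)=\big(f_{\theta,t}^{\chi(y)}(x),\,y\big),\qquad G''_{\theta,t}(x,y)=\big(x,\,\beta'_{x,\theta,t}(y)\big).
\]
These are compactly supported homeomorphisms of $\R^{24}$, equal to the identity for $t\in\{0,1\}$. The composite $G=G'\circ G''$ agrees with $F$, and hence with $\Psi$, on a fixed neighbourhood of $\{y=0\}$. So we may take $\Theta_{\theta,t}=G_{\theta,t}^{-1}\circ\Psi_{\theta,t}$.
\end{proof}

We now choose the set $U$ of \eqref{eq:U} large enough that $\psi$ and $\Theta$ are supported in $U$, and that $\Psi$ is supported in $\{|x|<R,\ |y|<r_2\}$.

\subsection{The class over a point}

\begin{LL}\label{lem:slice}
The class $c=\iota^*s(\psi,\Theta)\in E^0(P^{20})$ satisfies $\delta c\neq0$.
\end{LL}
\begin{proof}
By Lemma~\ref{lem:derivative} we have $\delta c=\pm\sigma^*[D\psi|_\ell]$. Consider the matrices
\[
D\Psi_{\theta,t}(x,ry_0),\qquad (r,t)\in[0,r_2]\times[0,1].
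\]
They are the identity for $|x|\geq R$, and on the two edges $t=0$ and $r=r_2$ of the rectangle. On the edge $t=1$ they give $D\psi|_\ell$, extended by the identity to $r\leq r_1$. On the edge $r=0$ they give
\[
DF_{\theta,t}(x,0)=df_{\theta,t}(x)\oplus df_{\theta,t}(x)^{-T}.
\]
The classes in $KO^{-1}(S^{13}\wedge S_+)$ defined by these last two edges therefore agree up to sign. Thus $\delta c=\pm2\sigma^*[df]$, which is non-zero in $\Z/7$ by Proposition~\ref{prop:f}(2).
\end{proof}

\subsection{Changing the framing}

\begin{LL}\label{lem:j}
There is a symplectic embedding $j:U\to\R^{24}$ such that the class $u\in\pi_{11}O$ of $Dj$ has $J(u)$ of order divisible by $7$.
\end{LL}
\begin{proof}
The complexified derivative of a Lagrangian immersion $\R^{12}\setminus\{0\}\to\mathbb C^{12}$ is a map to $\GL_{12}(\mathbb C)\simeq U(12)$. By the Gromov--Lees theorem \cite{Gr,Lees}, every homotopy class arises in this way. Choose an immersion which realises a generator of $\pi_{11}U(12)\cong\Z$.

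After a small Lagrangian perturbation its double points are transverse, so some round sphere centred at $0$ contains no preimage of a double point. The immersion is then an embedding on a thin annulus around this sphere. Reparametrising radially, we obtain a Lagrangian embedding of a neighbourhood of the annulus $A=\{r_1\leq|y|\leq r_2\}$, in the same homotopy class.

Regard $x$ as the fibre coordinate of $T^*A$. Weinstein's neighbourhood theorem extends the embedding to a symplectic embedding $j'$ of $\{|x|<\varepsilon R\}\times A$, for some $\varepsilon>0$. Along $A$, the derivative of $j'$ is homotopic to the complexified derivative of the Lagrangian embedding. Then
\[
j(x,y)=\varepsilon^{-1/2}j'(\varepsilon x,y)
\]
is a symplectic embedding of $U$ whose derivative generates $\pi_{11}U(12)$.

The cokernel of $\pi_{11}U(12)\to\pi_{11}O\cong\Z$ has order at most $2$, and $J:\pi_{11}O\to\pi_{11}^s\cong\Z/504$ is onto. So $J(u)$ has order divisible by $7$.
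\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $\varphi=j_*\psi$, with $j$ as in Lemma~\ref{lem:j}. This is a smooth family in $\Symp_c(\R^{24})$. The family $i_*\psi$ is null-homotopic through $\Psi$, so $s(i_*\psi)=0$ by Lemma~\ref{lem:euclid}. Theorem~\ref{thm:product} and Lemma~\ref{lem:toptriv} now give
\[
s(\varphi)=\pm J(u)\cdot c .
\]
This is non-zero by Lemma~\ref{lem:slice}, Lemma~\ref{lem:j} and Proposition~\ref{prop:alpha}.
\end{proof}

\appendix

\section{A product in $\Top/O$}\label{sec:app}

Here we prove Proposition~\ref{prop:alpha}. For a real vector bundle $V$, let $\ph_k(V)$ be the component of the Chern character of $V\otimes\mathbb C$ in degree $2k$. The expansion of $\log(x/\tanh x)$ gives, for the Hirzebruch class,
\begin{equation}\label{eq:L}
\log L(V)=\sum_{k\geq2\text{ even}}\mu_k\,\ph_k(V),\qquad\mu_k=2^k(2^{k-1}-1)\frac{B_k}{k}.
\end{equation}
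The rational class $L$ is also defined for stable topological bundles, and it satisfies the following integrality property.

\begin{TT}[{Sullivan; see \cite[Chapter 4]{MM}}]\label{thm:sullivan}
Let $\xi$ be a fibre homotopically trivial stable topological bundle over a finite complex $C$. Then $L(\xi)-1$ is the Pontryagin character of an element of $KO^0(C)\otimes\Z[\frac12]$.
\end{TT}

\begin{proof}[Proof of Proposition~\ref{prop:alpha}]
Represent $\gamma$ by a map $S^{29}\to S^{18}$, with mapping cone $C'$, and put
\[
C=C'\wedge S^2=S^{20}\cup_\gamma e^{32}.
\]
Suppose that $\gamma\cdot c=0$. Then $c$ extends from $P^{20}=S^{18}\wedge P^2$ to a class $\tilde c\in E^0(C'\wedge P^2)$. Consider the cofibre sequence
\[
C'\wedge S^1\to C'\wedge P^2\to C\xrightarrow{\ 7\ }C .
\]
The cells of $C'\wedge S^1$ have dimensions $19$ and $31$, so $KO^0(C'\wedge S^1)=0$. Hence $\delta\tilde c$ is the pullback of some $V\in KO^0(C)$. Since $\delta c\neq0$, the restriction of $V$ to $S^{20}$ is not divisible by $7$. Since $\delta\tilde c$ is topologically trivial, exactness gives
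\[
V=7\xi\quad\text{in }[C,B\Top]
\]
for some $\xi$. The groups $\pi_{19}^s$ and $\pi_{31}^s$ have no $7$-torsion, so $[C,BG]$ is finite of order prime to $7$. After multiplying $V$ and $\xi$ by this order, we may assume that $\xi$ is fibre homotopically trivial.

Use the cells of $C$ to identify $H^{20}(C;\Q)\oplus H^{32}(C;\Q)$ with $\Q^2$. The image of $KO^0(C)\otimes\Z_{(7)}$ under the Pontryagin character is the $\Z_{(7)}$-lattice $\Lambda$ spanned by $(1,e)$ and $(0,1)$, where $e\in\Q$ represents the $e$-invariant of $\gamma$. By \cite{Ad}, the $e$-invariant detects the $7$-torsion of $\pi_{11}^s$, so $7e$ is a unit of $\Z_{(7)}$. Thus
\[
(\ph_{10}V,\ \ph_{16}V)=(p,\ pe+q),\qquad p\in\Z_{(7)}^\times,\quad q\in\Z_{(7)} .
\]

Put $m_k=\mu_k/7$. Using $B_{10}=5/66$ and $B_{16}=-3617/510$, we find that $m_{10}$ and $m_{16}$ lie in $\Z_{(7)}$, and that
\begin{equation}\label{eq:m}
m_{10}=\frac{2^{10}\cdot73}{132}\equiv1,\qquad m_{16}=-\frac{2^{16}\cdot4681\cdot3617}{8160}\equiv4\pmod 7 .
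\end{equation}
Products of positive-degree classes vanish on the suspension $C$. So \eqref{eq:L} and the equation $V=7\xi$ give
\[
L(\xi)-1=\big(m_{10}\,p,\ m_{16}(pe+q)\big).
\]
By Theorem~\ref{thm:sullivan} this vector lies in $\Lambda$. Subtracting $m_{10}\,p\,(1,e)$ and $m_{16}\,q\,(0,1)$, we obtain
\[
(m_{16}-m_{10})\,pe\in\Z_{(7)}.
\]
As $p$ and $7e$ are units, this forces $m_{16}\equiv m_{10}\pmod 7$, which contradicts \eqref{eq:m}.
\end{proof}

\end{document}
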